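\documentclass[a4paper,oneside,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\renewcommand\epsilon\varepsilon
\renewcommand\phi\varphi
\renewcommand\geq\geqslant
\renewcommand\leq\leqslant
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\Af{\mathbb{A}}
\newcommand\OO{\mathcal{O}}
\newcommand\mm{\mathfrak{m}}
\DeclareMathOperator{\Pic}{Pic}

\numberwithin{equation}{subsection}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem*{The*}{Theorem}
\newtheorem{Cor}[Def]{Corollary}

\title{Forms of the affine line and Fano varieties without rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

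\begin{document}

\maketitle

\begin{abstract}
In every positive characteristic we construct Mori fibre spaces over a curve,
with smooth total space and terminal general fibres, that have no section.
We also prove that every purely inseparable form of an affine space is
dominated by a regular Fano variety, whose Picard group and separable points
we describe. This gives regular Fano varieties of arbitrarily large index over
$\overline{\mathbb{F}}_p(t)$. Over a global function field, it gives regular
Fano varieties with only finitely many points in each finite separable
extension.
\end{abstract}

{\bf MSC2020 Classification Codes}: 14G05; 14G17; 14J45; 14C22; 14R10.

\tableofcontents

\section*{Introduction and statement of the main results}

Over an imperfect field $k$, a form $X$ of the affine line can be very far
from a rational curve. It may have no rational point, its regular completion
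may have any large genus among infinitely many values, and its Picard group
may be infinite. These curves were studied by P.~Russell \cite{Rus}, by
T.~Kambayashi, M.~Miyanishi and M.~Takeuchi \cite{KMT}, and by R.~Achet
\cite{Ach}, whose work on their Picard groups and completions is our starting
point.

In dimension one, most of this behaviour disappears when the regular
completion has ample anticanonical bundle. The completion is then a conic.
By Tsen's theorem it has a rational point if $k$ is the function field of a
curve over an algebraically closed field, and it is rational as soon as it has
a point. In this article we show that no such statement holds in higher
dimension.

Let us recall what is known. In characteristic zero, a Fano variety with log
terminal singularities is rationally connected \cite{Zha}. By the theorem of
T.~Graber, J.~Harris and J.~Starr \cite{GHS}, every Mori fibre space over a
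curve therefore has a section. In characteristic $p$, A.~J.~de~Jong and
J.~Starr \cite{dJS} obtained a section when the geometric generic fibre is
normal and has a very free rational curve in its smooth locus. F.~Bernasconi
and H.~Tanaka \cite[Th.~1.2]{BT} treated Fano fibrations of dimension three
over a curve. They found a section if $p\geq 7$, and a purely inseparable
multisection of degree at most $4$ for every $p$.

Our first result carries the arithmetic of a form of an affine space over to a
Fano variety. It applies to every form of $\Af^1_k$, and to every torsor under
a smooth connected unipotent group.

\begin{The*}[\ref{th_forms}]
Let $k$ be an imperfect field, and let $U$ be a form of $\Af^n_k$ that is
split by a purely inseparable extension. There are a form $X$ of
$\mathbb{G}_{a,k}$ and an integer $\delta$ such that, for every large $N$,
there is a regular Fano variety $V$ over $k$ with a dense open subset $V_0$
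having the following properties.
\begin{enumerate}[(i)]
\item $V_0$ is a smooth closed subvariety of codimension $\delta$ in
$U\times X^N$, and it dominates $U$.
\item $V(F)=V_0(F)$ for every separable extension $F$ of $k$.
\item $\Pic(V)\cong\ZZ\oplus\Pic(U\times X^N)$, and $V$ has Picard number one.
\end{enumerate}
If $U$ is a non trivial form of $\Af^1_k$, the same holds with $X=U$.
\end{The*}

In particular, over $\overline{\mathbb{F}}_p(t)$ there are regular Fano
varieties all of whose closed points have degree divisible by a prescribed
power of $p$ (Corollary \ref{cor_index}). Over every imperfect field there is
a regular Fano variety with no rational curve defined over the separable
closure. If the field is finitely generated, this variety has finitely many
points in each finitely generated separable extension
(Corollary \ref{cor_finite}). J.~Koll\'ar \cite{Kol} had found regular cubic
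hypersurfaces with three rational points in characteristic $3$, over fields
whose degree of imperfection grows with the dimension. Here the field is
given in advance, and it may be a global field.

The varieties of Theorem \ref{th_forms} are not geometrically normal. Our main
theorem shows that mild singularities of the geometric fibres do not restore
the existence of sections.

\begin{The*}[\ref{th_main}]
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$r\geq p+3$. In every large dimension there is a Fano variety $T$ over $k$, of
Picard number one, with terminal hypersurface singularities and with singular
locus of codimension at least $r$, and there are Mori fibre spaces
$\phi:\mathcal{V}\rightarrow B$ of both kinds below, such that $\mathcal{V}$
is smooth and projective and $\phi$ has no section.
\begin{enumerate}[(i)]
\item $B$ is an elliptic curve and every closed fibre is isomorphic to $T$.
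\item $B=\PP^1_k$, the variety $\mathcal{V}$ is Fano, the closed fibres over
$\Af^1_k$ are isomorphic to $T$, and the fibre at infinity has multiplicity
$p$.
\end{enumerate}
\end{The*}

Hence there is a regular, geometrically terminal Fano variety without rational
points over the function field of any curve over $k$
(Corollary \ref{cor_C1}). None of our examples without points is smooth over
its ground field. We do not know whether a smooth Fano variety over such a
field always has a point.

The closest earlier results concern the Picard schemes of Fano varieties.
S.~Schr\"oer \cite{Sch} and Z.~Maddock \cite{Mad} constructed del Pezzo
surfaces with ${\rm H}^1(\OO)\neq 0$ over imperfect fields of characteristic
$2$. H.~Tanaka \cite{Tan} found Mori fibre spaces with relatively torsion line
bundles in characteristics $2$ and $3$. Recently J.~Waldron and J.~Witaszek
\cite{WW} constructed, in characteristic $2$, a smooth Fano fourfold with
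${\rm H}^1(\OO)\neq 0$ and with no free rational curve. Our variety $T$ is an
$\alpha_p$-torsor over a smooth Fano variety, so it is related to their
example. The work lies in obtaining such a torsor for every $p$ with control
of its singularities.

Both theorems come from one observation. If an infinitesimal equivalence
relation on the affine line is applied diagonally to $N$ coordinates, then the
quotient of $\PP^N$ has a singular locus of bounded dimension, and its
canonical class differs from that of $\PP^N$ by a bounded amount. Cutting away
the singular locus leaves a Fano variety when $N$ is large. The cutting is the
method of Godeaux and Serre \cite{Ser}. A quotient of $\PP^3$ by a diagonal
vector field was used by M.~Hirokado \cite{Hir}. The twisting by $\alpha_p$ in
Subsection \ref{sub_twist} is the one that produces quasi-hyperelliptic
surfaces in \cite{BM}.

Section \ref{sec_quot} contains the Bertini argument common to the two
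theorems. They are proved in Sections \ref{sec_forms} and \ref{sec_mori},
which are independent of each other.
\medskip

{\bf Conventions}: All fields have characteristic $p>0$. We write
$\overline{k}$ for an algebraic closure of $k$, $k_s$ for the separable
closure, and $\kappa(Z)$ for the function field of an integral scheme $Z$.
Separable extensions need not be algebraic. A {\it form} of $\Af^n_k$ is a
$k$-scheme that becomes isomorphic to the affine space over some field
extension, which is said to {\it split} it. A form of $\Af^1_k$ is split by a
finite purely inseparable extension \cite[1.1]{Rus}.

A {\it Fano variety} is a geometrically integral, normal, Gorenstein
projective scheme $V$ over a field, such that $\omega_V^{-1}$ is ample. Let
$\phi:\mathcal{V}\rightarrow B$ be a morphism from a smooth projective variety
onto a smooth curve. It is a {\it Mori fibre space} if
$\phi_*\OO_{\mathcal{V}}=\OO_B$, the sheaf $\omega_{\mathcal{V}}^{-1}$ is
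$\phi$-ample, and the relative Picard number is one. A normal Gorenstein
variety is {\it terminal} if every exceptional prime divisor on a normal
birational model has positive discrepancy.

\section{Inseparable quotients of the projective space}\label{sec_quot}

\subsection{Sections of bounded degree}\label{sub_setting}

In this Section $k$ is an infinite field and $k'$ is a finite purely
inseparable extension of $k$. We consider
$\PP={\rm Proj}\,k'[t_0,\dots,t_m]$ as a $k$-scheme. Let $L=\kappa(\PP)$, and
let $L_0\supset k$ be a subfield such that $L/L_0$ is purely inseparable of
degree $e$. Then $L^e\subset L_0$.

Let $P$ be the normalisation of ${\rm Proj}\,k[t_0^e,\dots,t_m^e]$ in $L_0$.
The natural morphism $\pi:\PP\rightarrow P$ is a finite universal
homeomorphism. We identify the two topological spaces, so that
$\OO_P=\OO_\PP\cap L_0$. By construction, $P$ carries an ample and globally
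generated line bundle $\mathcal{A}$ with $\pi^*\mathcal{A}\cong\OO(e)$. We put
$\omega_\pi=\mathcal{H}om_{\OO_P}(\OO_\PP,\OO_P)$, which is an
$\OO_\PP$-module.

\begin{Def}
Let $\delta$ and $c$ be integers with $1\leq\delta<m$ and $c\geq 0$. We say
that $P$ is {\it of type} $(e,\delta,c)$ if there is a closed subset
$\Sigma\subset\PP$ of dimension less than $\delta$ such that $\pi$ is flat on
$\PP^\circ=\PP\setminus\Sigma$, and $\omega_\pi\otimes\OO(c)$ has a non zero
section on $\PP^\circ$.
\end{Def}

Suppose that this holds, and let $P^\circ=\pi(\PP^\circ)$. By flat descent
$P^\circ$ is regular, so $\omega_\pi$ is invertible on $\PP^\circ$. As
$\Sigma$ has codimension at least two, $\omega_\pi\cong\OO(-c')$ on
$\PP^\circ$ for some $c'\leq c$. Duality for the finite flat morphism $\pi$
gives
\begin{equation}\label{eq_can}
\pi^*\omega_{P^\circ}\cong\omega_{\PP^\circ}\otimes\omega_\pi^{-1}
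\cong\OO(c'-m-1).
\end{equation}
What matters in the next Lemma is that the bound does not depend on $m$.

\begin{Lem}\label{lem_jets}
Let $P$ be of type $(e,\delta,c)$, and let $b\geq c+3e$ be a multiple of $e$.
Let $\xi$ be a closed point of $P^\circ_{\overline{k}}$, with local ring
$(A_0,\mathfrak{n})$. Then the restriction map
\[
{\rm H}^0(P,\mathcal{A}^{b/e})\otimes_k\overline{k}\rightarrow
\mathcal{A}^{b/e}\otimes A_0/\mathfrak{n}^3
\]
is surjective.
\end{Lem}

\begin{proof}
On $P^\circ$, the sheaf $\OO_P$ is locally a direct summand of $\OO_\PP$. So
evaluation at $1$ is a surjection $\pi_*\omega_\pi\rightarrow\OO_{P^\circ}$.
Twisting it, we get a surjection
\[
\tau:\pi_*\OO_{\PP^\circ}(b-c')\rightarrow\mathcal{A}^{b/e}_{|P^\circ}.
\]
The scheme $\PP\times_k\overline{k}$ is a projective space over
$k'\otimes_k\overline{k}$. Let $(A,\mathfrak{M})$ be its local ring at the
point above $\xi$. Since $A/\mathfrak{n}A$ has length $e$, we have
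$\mathfrak{M}^{3e}\subset\mathfrak{n}^3A$. The polynomials of degree less than
$3e$ in affine coordinates, with coefficients in $k'\otimes_k\overline{k}$,
map onto $A/\mathfrak{M}^{3e}$. Hence the forms of degree $b-c'$ map onto
$\OO(b-c')\otimes A/\mathfrak{n}^3A$, and their images under $\tau$ map onto
$\mathcal{A}^{b/e}\otimes A_0/\mathfrak{n}^3$. Finally, sections of
$\mathcal{A}^{b/e}$ on $P^\circ$ extend to $P$, because $P$ is normal.
\end{proof}

\subsection{Complete intersections}

A {\it general} element of a $k$-vector space is one that lies in a suitable
dense Zariski open subset. Since $k$ is infinite, it is enough to find this
subset over $\overline{k}$.

\begin{Pro}\label{pro_ci}
Let $P$ be of type $(e,\delta,c)$, let $b\geq c+3e$ be a multiple of $e$, and
suppose that $m\geq c+\delta b+3$. Let $V\subset P$ be the zero scheme of
general sections $s_1,\dots,s_\delta$ of $\mathcal{A}^{b/e}$, and let
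$Y=\pi^{-1}(V)$.
\begin{enumerate}[(i)]
\item $V$ is contained in $P^\circ$. It is regular and geometrically
irreducible of dimension $m-\delta$, and it is smooth wherever $P$ is smooth.
\item $\Pic(Y)=\ZZ\,\OO_Y(1)$, and $V$ has Picard number one.
\item $\omega_V^{-1}$ is ample.
\end{enumerate}
\end{Pro}

\begin{proof}
As $\mathcal{A}$ is globally generated and $\dim\Sigma<\delta$, a general $V$
does not meet $\pi(\Sigma)$. Let $\xi$ be a closed point of
$P^\circ_{\overline{k}}$. Its cotangent space has dimension at least $m$.
Consider the tuples $(s_i)$ that vanish at $\xi$ and have linearly dependent
differentials there. By Lemma \ref{lem_jets} they have codimension at least
$\delta+(m-\delta+1)>m$. So for a general tuple the differentials are
independent at every closed point of $V_{\overline{k}}$.

It follows that $V$ is smooth where $P$ is. Moreover, if $\zeta$ is a closed
point of $V$, the classes of the $s_i$ in $\mm_{P,\zeta}/\mm_{P,\zeta}^2$ are
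independent, since their images in the geometric cotangent space are. Thus $V$
is regular of dimension $m-\delta$.

The scheme $Y$ is a complete intersection of dimension at least three in
$\PP$. So it is geometrically connected, and $\Pic(Y)$ is freely generated by
$\OO_Y(1)$ by the theorem of Grothendieck and Lefschetz
\cite[XII, Cor.~3.7]{SGA2}, which needs no smoothness assumption. Now
$V_{k_s}$ is regular and connected, hence irreducible. The norm map shows that
the kernel of $\Pic(V)\rightarrow\Pic(Y)$ is killed by $e$. This proves $(i)$
and $(ii)$.

By adjunction and \eqref{eq_can},
$\pi^*\omega_V\cong\OO_Y(c'+\delta b-m-1)$. The degree is negative and $\pi$
is finite and surjective, whence $(iii)$.
\end{proof}

\section{Fano varieties attached to the forms of the affine space}
\label{sec_forms}

\subsection{Descent data}

In this Section $k$ is imperfect, and $k'$ is a purely inseparable extension
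of finite degree $e>1$. The ring $\Lambda=k'\otimes_k k'$ is local, with
nilpotent maximal ideal $\mm$ and residue field $k'$. We consider it as a
$k'$-algebra through the first factor.

Let $Z$ be a form of $\Af^m_k$ split by $k'$, and choose coordinates
$S=\OO(Z)\otimes_k k'=k'[t_1,\dots,t_m]$. For $g\in S$, we write $g$ for
$g\otimes 1$ and $g'$ for $1\otimes g$ in
\[
S\otimes_{\OO(Z)}S=S\otimes_{k'}\Lambda=\Lambda[t_1,\dots,t_m].
\]
Then $g'\equiv g$ modulo $\mm$. For a form $X$ of $\Af^1_k$ with coordinate
$x$, we thus have
\begin{equation}\label{eq_datum}
x'=x+\epsilon_0+\epsilon_1x+\dots+\epsilon_dx^d,\qquad \epsilon_j\in\mm.
\end{equation}

\begin{Lem}\label{lem_d}
The form $X$ is trivial if and only if $\epsilon_j=0$ for all $j\geq 2$.
\end{Lem}

\begin{proof}
The condition says that the subspace $k'\oplus k'x$ is stable under the
descent datum, that is, defined over $k$. If it is, it contains a non constant
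element $g$ of $\OO(X)$, and then $\OO(X)=k[g]$. Conversely, if
$\OO(X)=k[g]$, then $g$ has degree one in $x$.
\end{proof}

From now on $X$ is non trivial, and we take $d\geq 2$ with $\epsilon_d\neq 0$.
Let $U$ be a form of $\Af^n_k$ split by $k'$, with coordinates
$y_1,\dots,y_n$.

\begin{Def}
We say that $X$ is {\it adapted} to $U$ if, for every $j\geq 2$, the
coefficients of the terms of degree $j$ in $y_1',\dots,y_n'$ lie in the ideal
of $\Lambda$ generated by the $\epsilon_i$ with $i\geq j$.
\end{Def}

Clearly $X$ is adapted to itself.

\begin{Lem}\label{lem_adapted}
There is a non trivial form of $\mathbb{G}_{a,k}$, split by $k'$, that is
adapted to $U$.
\end{Lem}

\begin{proof}
Write $k'=k(a_1,\dots,a_s)$ with $a_l\notin k$. Let $q\geq e$ be a power of
$p$ that is at least the degree of each $y_l'$. Let $X$ be the subgroup of
$\mathbb{G}_{a,k}^2$ defined by
\[
v^q=u+a_1^qu^{q}+\dots+a_s^qu^{q^s}.
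\]
The function $x=v-\sum_l a_lu^{q^{l-1}}$ satisfies $x^q=u$, so
$\OO(X)\otimes_k k'=k'[x]$. Moreover
\[
x'=x+\sum_{l}(a_l-a_l')\,x^{q^l}.
\]
The elements $a_l-a_l'$ are non zero and generate $\mm$. So $X$ is non trivial
by Lemma \ref{lem_d}, and it is adapted to $U$.
\end{proof}

\subsection[A completion of the product]{A completion of $U\times X^N$}

Let $X$ be adapted to $U$, let $N\geq d$, and put $Z=U\times X^N$ and
$m=n+N$. The coordinates $y_1,\dots,y_n,x_1,\dots,x_N$ identify $Z_{k'}$ with
the complement of a hyperplane $W$ in $\PP=\PP^m_{k'}$. We apply Subsection
\ref{sub_setting} with $L_0=\kappa(Z)$. Then $P$ is a normal completion of
$Z$, with boundary $\pi(W)$.

Let $\Sigma\subset W$ be the locus where the homogeneous coordinates
$x_1,\dots,x_N$ take fewer than $d$ distinct non zero values. It is a finite
union of linear subspaces of dimension less than
\[
\delta=n+d-1.
\]
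Let $z$ be a variable, put $\eta_j=\epsilon_jz^{1-j}$ for $2\leq j\leq d$, and
let
\[
\widetilde{\Lambda}=\Lambda[z,\eta_2,\dots,\eta_d]\subset\Lambda[z,z^{-1}].
\]
The $\eta_j$ are nilpotent, so $\widetilde{\Lambda}$ is a finitely generated
torsion free graded $k'[z]$-module. It therefore has a basis
$(\lambda_\alpha z^{-m_\alpha})$, where $(\lambda_\alpha)$ is a $k'$-basis of
$\Lambda$. We fix a positive multiple $M$ of $e$ with $m_\alpha\leq M$ for all
$\alpha$. Neither $\delta$ nor $M$ depends on $N$.

\begin{Pro}\label{pro_completion}
With this choice of $\Sigma$:
\begin{enumerate}[(i)]
\item $P$ is of type $(e,\delta,M)$.
\item No point of $P^\circ\setminus Z$ has a residue field separable over $k$.
\item There is a prime divisor $H$ on $P^\circ$ with
$\pi^*H=W\cap\PP^\circ$.
\item $\pi^*\pi_*\OO_{\PP^\circ}\cong\bigoplus_\alpha\OO(m_\alpha)$.
\end{enumerate}
\end{Pro}

\begin{proof}
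Outside $W$ the morphism $\pi$ is the flat projection $Z_{k'}\rightarrow Z$.
Let $\xi\in W\setminus\Sigma$, let $A=\OO_{\PP,\xi}$ and
$A_0=\OO_{P,\xi}=A\cap L_0$. We may suppose that the homogeneous coordinate
$x_1$ does not vanish at $\xi$. Then $A$ is a localisation of the polynomial
ring over $k'$ in
\[
z=1/x_1,\qquad u_i=x_i/x_1\ \ (i\geq 2),\qquad v_l=y_l/x_1.
\]
We also put $u_1=1$. The map $g\mapsto g'$ extends to a homomorphism
$L\rightarrow L\otimes_{L_0}L=L\otimes_{k'}\Lambda$. In this last ring,
consider the image $R$ of $A\otimes_{A_0}A$, and the subring
$\widetilde{R}=A\otimes_{k'[z]}\widetilde{\Lambda}$. We first prove that
\begin{equation}\label{eq_R}
R=\widetilde{R}.
\end{equation}

Let $I$ be the ideal of $\widetilde{R}$ generated by $\mm$ and the $\eta_j$.
It is nilpotent, and $\widetilde{R}=A\oplus I$. By \eqref{eq_datum},
\[
zx_i'=u_i+\theta_i,\qquad
\theta_i=\epsilon_0z+\epsilon_1u_i+\sum_{j=2}^d\eta_ju_i^j\in I.
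\]
If $2\leq j\leq i$, then $\epsilon_iz^{1-j}=z^{i-j}\eta_i\in I$. Since $X$ is
adapted to $U$, it follows that $zy_l'=v_l+\psi_l$ with $\psi_l\in I$.
Therefore
\begin{equation}\label{eq_prime}
z'=\frac{z}{1+\theta_1},\qquad u_i'=\frac{u_i+\theta_i}{1+\theta_1},\qquad
v_l'=\frac{v_l+\psi_l}{1+\theta_1}.
\end{equation}
So $g'\in g+I$ for every polynomial $g$ in these coordinates, and then for
every $g\in A$. This shows that $R\subset\widetilde{R}$.

Conversely, $R$ contains $A$ and $\Lambda$, and it contains the elements
\[
u_i'-u_i\equiv\sum_{j=2}^d(u_i^j-u_i)\,\eta_j \pmod{\mm A+I^2}.
\]
The matrix $(u_i^j-u_i)_{i,j}$ has rank $d-1$ over the residue field of $\xi$.
Indeed, a relation between its columns gives a polynomial
$\sum_j c_j(u^j-u)$ of degree at most $d$ that vanishes at $0$ and at all the
$u_i(\xi)$. These are at least $d+1$ distinct values, as $\xi\notin\Sigma$, so
the polynomial is zero. The matrix thus has a left inverse over $A$. Since
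$\mm$ and the $\eta_j$ generate the $A$-module $I/I^2$, the map
$R\cap I\rightarrow I/I^2$ is surjective. As $I$ is nilpotent, this proves
\eqref{eq_R}.

In particular $R$ is free of rank $e$ over the local ring $A$. It is generated
by the $a'$ with $a\in A$, so it has a basis $a_1',\dots,a_e'$ with
$a_i\in A$. Then $(a_i)$ is a basis of $L$ over $L_0$. Let $a\in A$ and write
$a=\sum c_ia_i$ with $c_i\in L_0$. We get $a'=\sum c_ia_i'$, so
$c_i\in A\cap L_0=A_0$. Thus $A$ is free over $A_0$, and
\[
A\otimes_{A_0}A=\widetilde{R}=\bigoplus_\alpha A\,\lambda_\alpha z^{-m_\alpha}.
\]
Hence $\pi$ is flat on $\PP^\circ$. As $z$ is a local equation of $W$, we also
see that $\pi^*\pi_*\OO_{\PP^\circ}$ is the subsheaf
$\bigoplus_\alpha\OO(m_\alpha W)\lambda_\alpha$ of $L\otimes_{k'}\Lambda$,
which is $(iv)$.

After the faithfully flat base change $A_0\rightarrow A$, the inclusion
$A_0\otimes_k k'\subset A$ becomes the inclusion
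$A\otimes_{k'}\Lambda\subset\widetilde{R}$. The cokernel of the latter is
killed by $z^M\in A_0$, and the class of $\eta_d$ in it is non zero. So
\[
z^MA\subset A_0\otimes_k k'\varsubsetneq A.
\]
A non zero linear form $k'\rightarrow k$ defines a section of $\omega_\pi$
outside $W$. By the first inclusion, it has a pole of order at most $M$ along
$W$. This completes the proof of $(i)$. By the second inclusion,
$A_0\otimes_k k'$ is not normal, so $P$ is not smooth at $\xi$. A regular
scheme of finite type over $k$ is smooth at every point with separable residue
field, whence $(ii)$.

Finally, $z$ and $z'$ generate the same ideal of $A\otimes_{A_0}A$, by
\eqref{eq_prime}. So $W\cap\PP^\circ$ descends to a closed subscheme $H$ of
$P^\circ$, and $H$ is integral because $W$ is.
\end{proof}

\subsection{Separable points and Picard group}

\begin{The}\label{th_forms}
Let $k$ be an imperfect field, and let $U$ be a form of $\Af^n_k$ that is
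split by a purely inseparable extension. There are a form $X$ of
$\mathbb{G}_{a,k}$ and an integer $\delta$ such that, for every large $N$,
there is a regular Fano variety $V$ over $k$ with a dense open subset $V_0$
having the following properties.
\begin{enumerate}[(i)]
\item $V_0$ is a smooth closed subvariety of codimension $\delta$ in
$U\times X^N$, and it dominates $U$.
\item $V(F)=V_0(F)$ for every separable extension $F$ of $k$.
\item $\Pic(V)\cong\ZZ\oplus\Pic(U\times X^N)$, and $V$ has Picard number one.
\end{enumerate}
If $U$ is a non trivial form of $\Af^1_k$, the same holds with $X=U$.
\end{The}

\begin{proof}
Choose a finite purely inseparable extension $k'\neq k$ that splits $U$. Take
$X$ as in Lemma \ref{lem_adapted}, or $X=U$ for the last assertion. Fix a
multiple $b\geq 2M+3e$ of $e$. For large $N$ we can apply Proposition
\ref{pro_ci} to the completion $P$ of $Z=U\times X^N$. Let $V\subset P^\circ$
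be the resulting variety, let $Y=\pi^{-1}(V)$, and let $V_0=V\cap Z$.

$(i)$ The scheme $V_0$ is smooth because $Z$ is. Let $\Phi$ be the closure in
$P$ of a fixed closed fibre of $Z\rightarrow U$. A general $V$ meets $\Phi$ in
dimension $N-\delta$, and it meets $\Phi\setminus Z$ in dimension
$N-\delta-1$. So $V_0\rightarrow U$ has a non empty fibre of dimension
$N-\delta=\dim V-\dim U$, and it is dominant. Being regular, geometrically
irreducible and generically smooth, $V$ is geometrically integral. It is thus
a Fano variety, of Picard number one.

$(ii)$ This follows from Proposition \ref{pro_completion} $(ii)$, since a
subextension of a separable extension is separable.

$(iii)$ Let $K_P$ and $K_V$ be the kernels of
$\Pic(P^\circ)\rightarrow\Pic(\PP^\circ)$ and $\Pic(V)\rightarrow\Pic(Y)$.
Both targets are freely generated by the pull-back of $H$. Hence
\[
\Pic(P^\circ)=\ZZ H\oplus K_P,\qquad \Pic(V)=\ZZ H_{|V}\oplus K_V.
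\]
Since $P^\circ$ is regular and $Z=P^\circ\setminus H$, we have
$K_P\cong\Pic(Z)$. It remains to compare $K_P$ and $K_V$.

By faithfully flat descent, $K_V$ is the middle cohomology group of
\[
\OO(Y)^*\rightarrow\OO(Y\times_VY)^*\rightarrow\OO(Y\times_VY\times_VY)^*,
\]
and similarly for $K_P$. Let $\mathcal{R}=\pi^*\pi_*\OO_{\PP^\circ}$. Through
the first projection, the three rings of functions are the spaces of global
sections of $\OO$, $\mathcal{R}$ and $\mathcal{R}^{\otimes 2}$, on $Y$ for
$K_V$ and on $\PP^\circ$ for $K_P$. By Proposition \ref{pro_completion}
$(iv)$, these sheaves are sums of line bundles $\OO(j)$ with $j\leq 2M<b$. For
such $j$ the restriction
\[
{\rm H}^0(\PP^\circ,\OO(j))={\rm H}^0(\PP,\OO(j))\rightarrow
{\rm H}^0(Y,\OO(j))
\]
is bijective, since $Y$ is a complete intersection of positive dimension of
hypersurfaces of degree $b$. So restriction identifies the two complexes, and
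$K_V\cong K_P$.
\end{proof}

\subsection{Examples with few rational points}

\begin{Cor}\label{cor_index}
Let $k=k_0(t)$, where $k_0$ is any field of characteristic $p$, and let
$s\geq 1$. In every large dimension there is a regular Fano variety over $k$
all of whose closed points have degree divisible by $p^s$.
\end{Cor}

\begin{proof}
Let $q=p^{s+1}$, and let $X$ be the plane curve
\[
y^q=t^{-1}+x+tx^q.
\]
Over $k(t^{1/q})$ it is an affine line, with coordinate
$y-t^{-1/q}-t^{1/q}x$. Let $C$ be its regular completion, and let $F/k$ be a
finite extension with $C(F)\neq\emptyset$. We claim that $p^s$ divides
$[F:k]$.

At infinity the function $(y/x)^q$ takes the value $t$, so the claim holds for
a point at infinity. Let $(x,y)\in X(F)$, let $\nu$ be a normalised discrete
valuation of $F$ above $t=0$, and put $a=\nu(t)$. If $\nu(x)\leq -a$, then
$\nu(tx^q)<\nu(x)$ because $q>2$. So the term $x$ never has minimal valuation
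in the equation. Two of the numbers $q\nu(y)$, $-a$ and $a+q\nu(x)$ are
therefore finite and equal, and $q$ divides $2a$. Thus $p^s$ divides all the
ramification indices above $t=0$, and it divides $[F:k]$.

In particular $X$ is non trivial. Let $V$ be given by Theorem \ref{th_forms}
with $U=X$, and let $F$ be the residue field of a closed point of $V$. The
local ring at this point is regular, so it is dominated by a valuation ring of
$\kappa(V)$ with residue field $F$. The valuative criterion, applied to the
rational map $V\dashrightarrow C$, gives $C(F)\neq\emptyset$.
\end{proof}

\begin{Cor}\label{cor_finite}
Let $k$ be an imperfect field. In every large dimension there is a regular
Fano variety $V$ over $k$ such that, for every separable extension $F$ of $k$:
\begin{enumerate}[(i)]
\item every $F$-morphism $\PP^1_F\rightarrow V_F$ is constant;
\item if $F$ is finitely generated over $\mathbb{F}_p$, then $V(F)$ is finite.
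\end{enumerate}
\end{Cor}

\begin{proof}
Let $a\in k\setminus k^p$, let $q\geq 3$ be a power of $p$, and let $X$ be the
form $y^q=x+ax^q$ of $\mathbb{G}_{a,k}$. Its closure $C$ in $\PP^2_k$ meets
the line at infinity in the spectrum of the field $k(a^{1/q})$. So $C$ is
regular, of genus $(q-1)(q-2)/2>0$, and the same holds for $C_F$. Let $V$ be
given by Theorem \ref{th_forms} with $U=X$, so that $V_0\subset X^{N+1}$.

$(i)$ The function field of $\PP^1_F$ is separable over $k$, so the generic
point is sent into $V_0$. A non constant morphism would then give a dominant
map $\PP^1_F\rightarrow C_F$, contrary to L\"uroth's theorem.

$(ii)$ It suffices to see that $X(F)$ is finite. This is known (see \cite{Vol}
for global fields), and we recall an argument. As the genus is positive,
$X(F)$ injects into $\Pic^0(C_F)$. This group is contained in $\Pic(X_F)$,
which is a torsion group \cite[(2.1.3) and Th.~2.4]{Ach}. On the other hand,
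$\OO(X_F)$ is a localisation of a regular $\mathbb{F}_p$-algebra of finite
type, and the class group of such an algebra is finitely generated
\cite{Kah}. So $\Pic(X_F)$ is finite.
\end{proof}

\section{Mori fibre spaces without a section}\label{sec_mori}

Throughout this Section $k$ is algebraically closed and $r\geq p+3$ is fixed.

Over an imperfect field, the complement in $\PP^1$ of an inseparable point of
degree $p$ is a form of the affine line, with descent datum
$x'=x/(1-\epsilon x)$, where $\epsilon^p=0$. This is the action of $\alpha_p$
defined by the vector field $x^2\partial/\partial x$. We use $r$ such actions
at once. The non smooth locus, which was a divisor in Section
\ref{sec_forms}, will then have codimension at least $r$.

\subsection{A quotient and a torsor}

Let $N>r$, and let $(c_{ij})$ be an $N\times r$ matrix over $k$ in which any
$r$ rows are independent. On $k[w_1,\dots,w_r,x_1,\dots,x_N]$, consider the
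Euler derivation $E$ and the derivations
\[
D_j=\sum_{i=1}^N c_{ij}\,x_i^2\frac{\partial}{\partial x_i},
\qquad 1\leq j\leq r.
\]
The $D_j$ commute and are homogeneous of degree one. Moreover $D_j^p=0$,
since $D_j^p(x_i)=p!\,c_{ij}^p\,x_i^{p+1}$. So they define an action of
$\alpha_p^r$. A function is {\it invariant} if it is killed by all the $D_j$.

We apply Subsection \ref{sub_setting} with $k'=k$ and
$\PP={\rm Proj}\,k[w,x]$, so that $m=N+r-1$, and with $L_0$ the field of
invariant rational functions of degree zero. Let $\Sigma\subset\PP$ be the
locus where the vector fields $E,D_1,\dots,D_r$ on the cone are linearly
dependent.

\begin{Lem}\label{lem_sigma}
We have $\dim\Sigma\leq 2r-2$.
\end{Lem}

\begin{proof}
Consider a non trivial relation $\sum_j\lambda_jD_j=\mu E$ at a point $(w,x)$,
and put $\ell_i=\sum_jc_{ij}\lambda_j$. Then $\mu w=0$ and
$\ell_ix_i^2=\mu x_i$ for all $i$. If $\mu\neq 0$, we may take $\mu=1$. Then
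$w=0$ and each $x_i$ is $0$ or $1/\ell_i$, so these points form a set of
dimension at most $r$. If $\mu=0$, at most $r-1$ of the $\ell_i$ vanish. Then
at most $r-1$ of the $x_i$ are non zero, and these points form a set of
dimension at most $2r-1$.
\end{proof}

\begin{Lem}\label{lem_slice}
Every point of $\PP^\circ=\PP\setminus\Sigma$ has an affine neighbourhood on
whose punctured cone there are:
\begin{enumerate}[(i)]
\item homogeneous functions $h_1,\dots,h_r$ of degree $-1$, with $D_jh_j=1$
and $D_ih_j=0$ for $i\neq j$;
\item an invariant homogeneous unit $v$ of degree $1$.
\end{enumerate}
On this neighbourhood, if $u_j=vh_j$ and $f_j=u_j^p$, then $\OO_\PP$ has the
presentation
\begin{equation}\label{eq_pres}
\OO_\PP=\OO_P[u_1,\dots,u_r]/(u_1^p-f_1,\dots,u_r^p-f_r).
\end{equation}
\end{Lem}

\begin{proof}
It is enough to treat a closed point. Let ${\rm Spec}(S)$ be the punctured
cone over an affine neighbourhood in $\PP^\circ$, and let $a$ be a closed
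point of the cone above the given point. The $D_j$ are independent at every
point, so $\alpha_p^r$ acts freely. Hence ${\rm Spec}(S)$ is a torsor over the
spectrum of the ring $S'$ of invariants. An $\alpha_p$-torsor over an affine
scheme is obtained by extracting a $p$-th root. So there are functions $h_j$
with the required derivatives, and the monomials in the $h_j$ with exponents
less than $p$ form a basis of $S$ over $S'$. Replacing $h_j$ by its component
of degree $-1$ changes it by an invariant, so it preserves both properties.

The vector field $E-\sum_jE(h_j)D_j$ kills the $h_j$, and it does not vanish
at $a$. So there is a homogeneous $g\in S'$ with
$E(g)(a)=\deg(g)\,g(a)\neq 0$. The degree of $g$ is prime to $p$. There is
also an invariant of degree $p$ that does not vanish at $a$, namely the $p$-th
power of a coordinate. After shrinking the neighbourhood, a product of integer
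powers of these two functions gives $v$. Taking the part of degree zero of $S$
gives \eqref{eq_pres}.
\end{proof}

By Lemma \ref{lem_slice}, $\pi$ is flat of degree $p^r$ on $\PP^\circ$, and so
$P^\circ$ is smooth. The invariant functions of degree one form a line bundle
$\mathcal{L}$ on $P^\circ$, with $\pi^*\mathcal{L}\cong\OO(1)$. The operator
$(D_1\cdots D_r)^{p-1}$ is an $\OO_P$-linear map
$\OO_{\PP^\circ}\rightarrow\mathcal{L}^{r(p-1)}$. It does not vanish on
$(u_1\cdots u_r)^{p-1}$, so it is a non zero section of
$\omega_\pi\otimes\OO(r(p-1))$. Therefore $P$ is of type
\begin{equation}\label{eq_type}
(e,\delta,c)=(p^r,\ 2r-1,\ r(p-1)),
\end{equation}
which does not depend on $N$.

We now define a torsor over $P^\circ$. The local functions $h=\sum_jw_jh_j$
have degree zero and satisfy $D_jh=w_j$. So two of them differ by a section of
$\OO_P$. Put
\[
g_j=w_j/v\in\OO_P,\qquad f=h^p=\sum_{j=1}^r g_j^pf_j\in\OO_P.
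\]
The local covers $y^p=f$ glue to an $\alpha_p$-torsor over $P^\circ$, where
$\alpha_p$ acts by translation on $y$. The differentials $df$ glue to a global
form
\begin{equation}\label{eq_form}
df=\sum_{j=1}^r g_j^p\,df_j=\sum_{j=1}^r w_j^p\,\beta_j,
\qquad \beta_j=v^{-p}df_j.
\end{equation}
Changing $h_j$ adds to $f_j$ the $p$-th power of a section of $\OO_P$.
Changing $v$ multiplies $f_j$ and $v^p$ by the $p$-th power of the same unit
of $\OO_P$. Hence
\begin{equation}\label{eq_beta}
\beta_j\in{\rm H}^0(P^\circ,\Omega^1_{P^\circ}\otimes\mathcal{L}^{-p}).
\end{equation}

We record two more facts. Since $\PP$ is smooth, the Jacobian criterion
applied to \eqref{eq_pres} shows that $df_1,\dots,df_r$ are independent at
every point. Next, let $Q\subset P^\circ$ be defined by $w_1=\dots=w_r=0$. It
has dimension at most $m-r$. The forms $dg_1,\dots,dg_r$ are independent along
$Q$, because their pull-backs to $\PP$ are.

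\subsection{Singularities of the torsor}

Fix a multiple $b\geq c+3e$ of $e$, with $(e,\delta,c)$ as in \eqref{eq_type}.
For large $N$, let $V\subset P^\circ$ be given by Proposition \ref{pro_ci}. It
is a smooth Fano variety of dimension $n=N-r$, and we may suppose that $n>r$.
Let $T\rightarrow V$ be the restriction of the torsor. Let $J\subset\OO_V$ be
the ideal of the zero scheme of the form $df$ on $V$.

\begin{Lem}\label{lem_general}
If $V$ is general, then at every closed zero of $J$ there is a regular system
of parameters $z_1,\dots,z_n$ of $V$ such that $z_1^p,\dots,z_r^p\in J$.
\end{Lem}

\begin{proof}
By Lemma \ref{lem_jets}, the jets of order two of the equations
$s_1,\dots,s_\delta$ at a closed point $\xi\in P^\circ$ can be prescribed
freely. We count conditions, first on $Q$ and then outside $Q$.

Let $\xi\in Q$, and fix a subspace of dimension $r$ of the cotangent space at
$\xi$. Consider the tuples that vanish at $\xi$ and whose differentials are
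dependent modulo this subspace. They have codimension
\[
\delta+(m-r-\delta+1)>\dim Q.
\]
We apply this to the span of the $df_j$ and to the span of the $dg_j$. For a
general $V$, each of these two families stays independent on $V$ at every
point of $V\cap Q$. At such a point, \eqref{eq_form} gives
$J=(g_1^p,\dots,g_r^p)$, and we take $z_j=g_j$ for $j\leq r$.

Let $\xi\notin Q$. Then $df(\xi)\neq 0$ in the cotangent space of $P^\circ$.
The point $\xi$ is a zero of $J$ exactly when the $s_i$ vanish at $\xi$ and
$df(\xi)=\sum_i\lambda_i\,ds_i(\xi)$ for some $\lambda\neq 0$. Among the
tuples with independent differentials at $\xi$, this is a condition of
codimension $\delta+(m-\delta)=m$ on the jets of order one.

Fix such jets. The quadratic term of $f_{|V}-f(\xi)$ is the restriction, to
the tangent space of $V$, of the quadratic term of
$f-f(\xi)-\sum_i\lambda_is_i$. As $\lambda\neq 0$, it is a surjective affine
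function of the terms of order two of the $s_i$. The polar form of a general
quadratic form in $n$ variables has rank at least $n-1\geq r$, also when
$p=2$. So the tuples for which this rank is less than $r$ have codimension
greater than $m$.

For a general $V$, the Hessian matrix of $f_{|V}$ thus has rank at least $r$
at each zero of $J$ outside $Q$. Then $r$ of the partial derivatives of
$f_{|V}$ have independent linear terms. They lie in $J$, and we take them as
$z_1,\dots,z_r$.
\end{proof}

\begin{Pro}\label{pro_terminal}
If $V$ is general, then $T$ is a Fano variety of Picard number one. It has
terminal hypersurface singularities, and its singular locus has codimension at
least $r$.
\end{Pro}

\begin{proof}
Locally $T$ is the hypersurface $y^p=f$ in $V\times\Af^1_k$. It is singular
exactly above the zeros of $J$, which have codimension at least $r$ by Lemma
\ref{lem_general}. So $T$ is normal and Gorenstein. The morphism
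$T\rightarrow V$ is a finite flat universal homeomorphism, so $T$ is integral
of Picard number one. The relative dualising sheaf of an $\alpha_p$-torsor is
trivial: it is generated by the linear form $(\partial/\partial y)^{p-1}$.
Hence $\omega_T$ is the pull-back of $\omega_V$, and $T$ is Fano.

Let $\nu$ be the valuation of an exceptional prime divisor over $T$. If its
centre meets the smooth locus, its discrepancy is positive. Otherwise, choose
a closed point of the centre, and parameters $z_1,\dots,z_n$ at its image as
in Lemma \ref{lem_general}. The functions $z_1,\dots,z_r$ vanish on the
centre, so
\[
\mu=\min_{j\leq r}\nu(z_j)\geq 1.
\]
Since $z_j^p\in J$ for $j\leq r$, there is an index $i$ with
$\nu(\partial f/\partial z_i)\leq p\mu$. By adjunction, $\omega_T$ is locally
generated by
\[
\sigma=\frac{dy\wedge dz_1\wedge\dots\wedge\widehat{dz_i}\wedge\dots\wedge dz_n}
{\partial f/\partial z_i},
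\]
and the discrepancy is the order of $\sigma$ along the divisor. For $j\leq r$
and $j\neq i$, write $dz_j=z_j\cdot dz_j/z_j$. A wedge product of logarithmic
and regular forms has at most a simple pole. So the numerator has order at
least $(r-1)\mu-1$, and the discrepancy is at least
\[
(r-1-p)\mu-1\geq r-p-2\geq 1.\qedhere
\]
\end{proof}

\subsection{Proof of the main theorem}\label{sub_twist}

\begin{The}\label{th_main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let
$r\geq p+3$. In every large dimension there is a Fano variety $T$ over $k$, of
Picard number one, with terminal hypersurface singularities and with singular
locus of codimension at least $r$, and there are Mori fibre spaces
$\phi:\mathcal{V}\rightarrow B$ of both kinds below, such that $\mathcal{V}$
is smooth and projective and $\phi$ has no section.
\begin{enumerate}[(i)]
\item $B$ is an elliptic curve and every closed fibre is isomorphic to $T$.
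\item $B=\PP^1_k$, the variety $\mathcal{V}$ is Fano, the closed fibres over
$\Af^1_k$ are isomorphic to $T$, and the fibre at infinity has multiplicity
$p$.
\end{enumerate}
\end{The}

\begin{proof}
Let $T\rightarrow V$ be as in Proposition \ref{pro_terminal}. For $(i)$, let
$B'$ be a supersingular elliptic curve, on which the subgroup $\alpha_p$ acts
by translation. For $(ii)$, let $B'=\PP^1_k$, on which $\alpha_p$ acts by
translation of an affine coordinate $s$. In both cases the quotient
$B'\rightarrow B=B'/\alpha_p$ is the Frobenius morphism. It is a torsor,
except at infinity in case $(ii)$. The diagonal action on $T\times B'$ is
free, and we put
\[
\phi:\mathcal{V}=(T\times B')/\alpha_p\rightarrow B.
\]

The base change of $\mathcal{V}\rightarrow V$ by the faithfully flat morphism
$T\rightarrow V$ is the projection $T\times B'\rightarrow T$. So $\mathcal{V}$
is smooth over $V$, and hence over $k$. Likewise, where $B'\rightarrow B$ is a
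torsor, the base change of $\phi$ to $B'$ is the projection
$T\times B'\rightarrow B'$. The closed fibres there are isomorphic to $T$, and
$\phi_*\OO_{\mathcal{V}}=\OO_B$.

The morphism $\mathcal{V}\rightarrow V\times B$ is a finite universal
homeomorphism. So $\mathcal{V}$ is projective, and $\phi$ has relative Picard
number one because $V$ has Picard number one. As
$T\times B'\rightarrow\mathcal{V}$ is an $\alpha_p$-torsor, the pull-back of
$\omega_{\mathcal{V}}$ is $\omega_T\boxtimes\omega_{B'}$. Thus
$\omega_{\mathcal{V}}^{-1}$ is $\phi$-ample, and it is ample in case $(ii)$.

In case $(ii)$ the action multiplies $1/s$ by a unit. So the divisor
$T\times\{\infty\}$ descends to a prime divisor on $\mathcal{V}$. Since $B$
has coordinate $s^p$, the fibre at infinity is $p$ times this divisor.

Suppose finally that $\phi$ has a section, and let $\gamma:B\rightarrow V$ be
its projection to $V$. Pulling back $T\times B'\rightarrow\mathcal{V}$ by the
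section, we get an $\alpha_p$-torsor over $B$ with equivariant morphisms to
$T$ and to $B'$. So the torsor $\gamma^*T$ is generically isomorphic to
$B'\rightarrow B$. In particular it is generically reduced. Hence $\gamma^*f$
is not a $p$-th power in $\kappa(B)$, and
\[
\gamma^*(df)\neq 0.
\]
Then $\gamma$ is not constant. As $\mathcal{L}_{|V}$ is ample and $B$ has
genus at most one, the line bundle $\Omega^1_B\otimes\gamma^*\mathcal{L}^{-p}$
has negative degree. By \eqref{eq_beta}, every $\gamma^*\beta_j$ is zero. So
$\gamma^*(df)=0$ by \eqref{eq_form}, a contradiction.
\end{proof}

\begin{Cor}\label{cor_C1}
Let $k$ be algebraically closed of characteristic $p>0$. Let $K$ be the
function field of a curve over $k$, or a field of Laurent series over $k$. In
every large dimension there is a regular Fano variety over $K$, geometrically
terminal and of Picard number one, that has no $K$-rational point.
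\end{Cor}

\begin{proof}
Take $\phi$ as in Theorem \ref{th_main} $(ii)$, and let $t$ be the affine
coordinate of $B$. A $k((1/t))$-point of the generic fibre would extend to a
section over $k[[1/t]]$. This is impossible, because $1/t$ is locally on
$\mathcal{V}$ a unit times a $p$-th power.

By choosing an element of $K$ with a simple pole, we may suppose that
$k(t)\subset K\subset k((1/t))$. Then $K$ is separable over $k(t)$, so the
base change of the generic fibre to $K$ is regular. It has no $K$-point, and
over $\overline{K}$ it is isomorphic to $T_{\overline{K}}$. The latter variety
has the properties of Proposition \ref{pro_terminal}, since the equations of
$V$ are still general over $\overline{K}$.
\end{proof}

\end{document}
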